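\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{prop}{Properties}[section]
\newtheorem{Def}{Definition}[section]
\newtheorem{rmq}{Remark}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{nota}{Notation}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rin}{\rho^{\rm in}}
\newcommand{\rmid}{\rho^{\rm mid}}
\newcommand{\rout}{\rho^{\rm out}}
\newcommand{\pf}{\noindent\textit{Proof :} }
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1 :} }
\newcommand{\fin}{\hfill$\square$\par\medskip}

\title{\bf \large Type I blow-up and critical mass, without symmetry, for a parabolic system of chemotaxis with nonlinear sensitivity}
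\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Patlak-Keller-Segel system with the mass-critical sensitivity $\rho^{2/N}$, $N\geq3$, in its fully parabolic and parabolic-elliptic versions, in any smooth bounded domain. Without any assumption of symmetry or size, we prove that every finite time blow-up occurs at the self-similar rate $(T-t)^{-N/2}$. There are finitely many blow-up points, and each receives a Dirac mass strictly larger than the mass $M$ of the ground state. We deduce that $M$ is the critical mass in every domain, and that in a ball a solution, radial or not, is global if and only if its mass is at most $M$. The proof shows that a small aggregate cannot lose mass, which makes the square of its radius an almost concave function of time.
\end{abstract}

\section*{Introduction}

This paper deals with the formation of singularities in the following problem $(PKS^\tau)$ :
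\begin{align}
\rho_t&=\Delta\rho-\dv(\rho^q\,\nabla c) && t>0,\quad x\in\Omega, \label{eq1}\\
\tau c_t&=\Delta c+\rho && t>0,\quad x\in\Omega, \label{eq2}\\
\partial_\nu\rho-\rho^q\,\partial_\nu c&=0,\qquad c=0 && t>0,\quad x\in\partial\Omega, \label{eq3}
\end{align}
where $\Omega$ is a smooth bounded domain of $\R^N$ and
$$N\geq 3,\qquad q=\frac2N,\qquad \tau\geq0 .$$
The unknown $\rho$ is a density of cells, which climb the gradient of a chemical $c$ that they produce. Three facts about this model should be kept in mind :
\begin{itemize}
\item The mass $m=\int_\Omega\rho$ is conserved, and $q=2/N$ is the only power for which it is also scale invariant. Horstmann and Winkler \cite{HW} identified this power as the borderline between boundedness and blow-up.
\item In $\R^N$ there is a family of compactly supported steady states, which we call bubbles. They all have the same mass $M$.
\item For $\tau=0$ and radial solutions in a ball, the system reduces to the scalar equation $u_t=x^{2-\frac2N}u_{xx}+u\,u_x^q$, whose local theory is due to Montaru \cite{M1}.
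\end{itemize}

Building on \cite{M1}, Montaru proved in \cite{M2} that these radial solutions are global if $m\leq M$ and blow up in finite time if $m>M$. He also constructed self-similar solutions, for which $\|\rho(t)\|_\infty$ is a multiple of $(T-t)^{-N/2}$. He asked (\cite[Open problem ii)]{M2}) whether all solutions blow up at this rate (type I), or whether faster blow-up (type II) is possible.

We answer this question for the system itself, without symmetry and for every $\tau\geq0$. More precisely :
\begin{itemize}
\item Every finite time blow-up is of type I.
\item The blow-up set is finite, and each of its points receives a Dirac mass larger than $M$.
\item In every domain, all solutions with $m\leq M$ are global, and finite time blow-up occurs for each $m>M$. In a ball, \emph{all} solutions with $m>M$ blow up in finite time.
\end{itemize}

Let us compare with earlier work. For $N=2$, $q=1$, the conclusion is the opposite one : blow-up is of type II, see \cite{HV,RS,CGMN,Miz}. The formation of Dirac masses in that case was proved in \cite{SS}. For $q=1$ and $3\leq N\leq9$, type I estimates are known for radially decreasing solutions of the parabolic-elliptic system \cite{MS}, again through a scalar equation. For fully parabolic systems with nonlinear sensitivity, finite time blow-up has been obtained for radial solutions and supercritical exponents \cite{CS,CF} by the energy method of \cite{W13}. The system with diffusion $\Delta\rho^{2-2/N}$ and linear sensitivity has the same steady states as ours; see \cite{BCL} for its critical mass, \cite{BL} for its self-similar solutions and \cite{LM} for radial blow-up in its fully parabolic version when $N=3,4$. Other mass-critical systems are studied in \cite{W22,CG}. We know of no published type I estimate, in the spirit of \cite{GK1}, which covers all solutions of a fully parabolic chemotaxis system.

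The problem presents three difficulties :
\begin{itemize}
\item There is no comparison principle, and the second moment does not obey a closed virial identity.
\item Bubbles exist at all scales, so that type II blow-up cannot be excluded by a Liouville theorem.
\item The nonlinearity is not Lipschitz, and bubbles have a free boundary.
\end{itemize}
The last feature is also the reason for the result. Since $q<1$, the drift dominates diffusion where the density is small, and no mass can leave a bubble.

\tableofcontents

\section{Notation and strategy}

We write $B_R$ for the ball of radius $R$ centered at $0$, $\Gamma$ for the fundamental solution of $-\Delta$ in $\R^N$, and $G$ for the inverse of the Dirichlet Laplacian in the domain at hand. Densities are extended by zero. We set
$$p=\frac1{1-q}=\frac N{N-2},\qquad P(s)=\frac{s^{2-q}}{2-q},\qquad \Phi=pP,\qquad h(s)=\Phi'(s)=p\,s^{1-q}.$$

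Initial data satisfy $0\leq\rho_0\in C(\overline\Omega)$, $m=\int\rho_0>0$, $c_0\in C^1(\overline\Omega)$ and $c_0=0$ on $\partial\Omega$, with $c_0=G\rho_0$ if $\tau=0$. Their length scale is
$$\ell_0=\min\Big\{1,\ \|\rho_0\|_\infty^{-\frac1N},\ \|\nabla c_0\|_\infty^{-\frac1{N-1}},\ \|\nabla c_0\|_2^{-\frac2{N-2}}\Big\}.$$

\begin{Def}
A solution of $(PKS^\tau)$ on $[0,T)$ is a pair
$$0\leq\rho\in C([0,T)\times\overline\Omega)\cap L^2_{loc}([0,T),H^1(\Omega)),\qquad c\in C([0,T),C^1(\overline\Omega))$$
which takes the initial data and satisfies \eqref{eq1}--\eqref{eq3} in the weak sense. It is maximal if it has no extension, and its existence time is then denoted $T_{max}$.
\end{Def}

Maximal solutions exist (Lemma \ref{lem_local}). Our results hold for each of them, so uniqueness is neither needed nor claimed.

\begin{nota}
For a pair $(\rho,c)$ we set $j=\nabla\rho-\rho^q\nabla c$ and $f=\Delta c+\rho$. The free energy and its dissipation are
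$$F=\int\Big(\Phi(\rho)-\rho c+\frac12|\nabla c|^2\Big),\qquad D=\int_{\{\rho>0\}}\rho^{-q}|j|^2+\frac1\tau\int f^2 .$$
The last term is omitted if $\tau=0$, in which case $f=0$. If $\rho\notin H^1$, we set $D=\infty$.
\end{nota}

Minimizing in $c$, and using $\|\Gamma*\rho\|_\infty\leq C\|\rho\|_1^q\|\rho\|_\infty^{1-q}$, we get
\begin{equation}\label{Flow}
F(\rho,c)\geq F(\rho,G\rho)\geq\cF(\rho):=\int\Phi(\rho)-\frac12\int\rho\,\Gamma*\rho\geq-Cm^{1+q}\|\rho\|_\infty^{1-q}.
\end{equation}

\begin{Def}
The rescaling of $(\rho,c)$ with center $\xi$ and scale $r$ is
$$\hat\rho(y)=r^N\rho(\xi+ry),\qquad\hat c(y)=r^{N-2}c(\xi+ry),\qquad y\in\cO=(\Omega-\xi)/r .$$
\end{Def}
If time is divided by $r^2$, solutions are sent to solutions. Moreover $\hat F=r^{N-2}F$ and $\hat D=r^ND$.

\begin{Def}
Let $V$ be the radial solution of the Lane-Emden equation $-\Delta V=(V_+/p)^p$ in $\R^N$ which is positive exactly in $B_1$. We set
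$$Q=(V_+/p)^p,\qquad M=\int Q,\qquad W=\Gamma*Q .$$
The bubbles are the functions $Q_{z,l}=l^{-N}Q((\cdot-z)/l)$, where $z\in\R^N$ and $l>0$.
\end{Def}

Thus $V'<0$ away from $0$, $h(Q)=V_+$, $W=V+\kappa$ for a constant $\kappa>0$, and $W=M\Gamma$ outside $B_1$. The number $M$ is the critical mass denoted $\overline M$ in \cite{M2}. We use two known results, stated in our normalization.

\begin{prop}\label{known}
Let $0\leq\rho\in L^1(\R^N)\cap L^\infty(\R^N)$.
\begin{itemize}
\item[i)] {\rm\cite[Theorem 2.2]{CHVY}} If $P(\rho)\in H^1_{loc}$ and $\nabla P(\rho)=\rho\,\nabla\Gamma*\rho$, then $\rho$ is radially nonincreasing about some point.
\item[ii)] {\rm\cite[Section 3]{BCL}} $\frac12\int\rho\,\Gamma*\rho\leq(\|\rho\|_1/M)^q\int\Phi(\rho)$, with equality for $\rho=Q$.
\end{itemize}
\end{prop}

\begin{nota}
We set $Z=y\cdot\nabla W+(N-2)W$. We define $\psi$ by $\nabla\psi=-y\,Q^{1-q}$ and $\psi=0$ outside $B_1$. Finally, $\psi_0=\psi$ and $\psi_i=y_i\psi$ for $1\leq i\leq N$.
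\end{nota}

These functions are $C^{1,1}$ and supported in $\overline B_1$, and $-\Delta Z=\dv(yQ)$. Since $\psi>0$ in $B_1$, we have for $1\leq i,k\leq N$
\begin{equation}\label{ND}
\begin{gathered}
\int\psi\,\dv(yQ)=\int|y|^2Q^{2-q}=:\alpha_0>0,\qquad\int\psi_i\,\partial_kQ=-\alpha_1\delta_{ik}\ \text{ with }\alpha_1>0,\\
\int\psi\,\partial_kQ=\int\psi_i\dv(yQ)=0 .
\end{gathered}
\end{equation}

The proof of the type I estimate goes as follows.

\step{First step} if the estimate fails, there is a very small $a>0$ such that $\|\rho(t)\|_\infty\leq Q(0)\,[a(T-t)]^{-N/2}$ for all $t$, with equality at some time $t_*$. The energy then shows that any concentration at the scale $\sqrt{a(T-t)}$ is close to a bubble.

\step{Second step} a bubble of radius $\lambda$ and mass $M+\delta$ obeys $(\lambda^2)'\approx-k_0\delta$, where $k_0>0$. The error must be bounded by the dissipation itself, and not by a smaller power of it. The obstacle is the field created by the rest of the solution. We control it by a linear, quantitative form of the Steiner symmetrization argument of Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. The use of modulation parameters is classical, see for instance \cite{RS}.

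\step{Third step} with a suitable definition, $\delta$ is nondecreasing. So $\lambda^2$ is almost concave. It lies above the line $a(T-t)$ and touches it at $t_*$, so it stays comparable to this line at all earlier times. At $t=0$, this is absurd.

\section{Main results : blow-up rate, collapse and critical mass for problem $(PKS^\tau)$}

A point $x_0\in\overline\Omega$ is a blow-up point if $\rho$ is unbounded in every neighbourhood of $(T_{max},x_0)$.

\begin{thm}\label{thm_rate}
Let $N\geq3$, $\tau\geq0$, and let $\Omega$ be a smooth bounded domain. Let $(\rho,c)$ be a maximal solution of $(PKS^\tau)$ with $T=T_{max}<\infty$.
\begin{itemize}
\item[i)] There exists $C>0$ such that, for $t$ close to $T$,
$$\frac1C\leq(T-t)^{\frac N2}\|\rho(t)\|_\infty\leq C,\qquad\frac1C\leq-(T-t)^{\frac N2-1}F(t)\leq C .$$
\item[ii)] The set $\cS$ of blow-up points is nonempty and has fewer than $m/M$ elements.
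\item[iii)] There exist $\rho_T\in L^1(\Omega)$ and numbers $m_x>M$ such that, in the sense of measures on $\overline\Omega$,
$$\rho(t)\underset{t\to T}{\rightharpoonup}\rho_T+\sum_{x\in\cS}m_x\,\delta_x .$$
\end{itemize}
\end{thm}

We say that $\Omega$ is strictly star-shaped if $(x-x_*)\cdot\nu>0$ on $\partial\Omega$ for some $x_*$.

\begin{thm}\label{thm_mass}
Let $N\geq3$, $\tau\geq0$, and let $\Omega$ be a smooth bounded domain. Let $(\rho,c)$ be a maximal solution of mass $m$.
\begin{itemize}
\item[i)] If $m\leq M$, then $T_{max}=\infty$. If $m<M$, then $\rho$ is also bounded.
\item[ii)] For $m>M$ and $\gamma>0$, there exist $\ell_*,C>0$, depending only on $\Omega,\tau,m,\gamma$, such that
$$\ell_0<\ell_*\ \text{ and }\ F(0)<-\gamma\,\ell_0^{2-N}\quad\Longrightarrow\quad T_{max}\leq C\ell_0^2 .$$
For small $\gamma$, these conditions define a nonempty open set of data of mass $m$.
\item[iii)] If $\Omega$ is strictly star-shaped and $F(0)\leq0$, then $T_{max}<\infty$.
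\item[iv)] If $\Omega$ is a ball, then $T_{max}<\infty$ if and only if $m>M$.
\end{itemize}
\end{thm}

\begin{rmq}
We do not prove convergence to a self-similar profile. We also leave open the boundedness of global solutions with $m\geq M$. The Dirichlet condition on $c$, which is that of \cite{M1,M2}, is used in an essential way.
\end{rmq}

\section{Additional results}

\subsection{An a priori estimate}

Both theorems rest on the following estimate, which does not assume that $T$ is a blow-up time.

\begin{thm}\label{thm_apriori}
There exist $\theta,C>0$, depending only on $\Omega,\tau,m$, such that every solution of mass $m$ on $[0,T)$ with $T\leq\theta$ satisfies
\begin{equation}\label{apriori}
\|\rho(t)\|_\infty\leq C\left(\frac{1+T/\ell_0^2}{T-t}\right)^{N/2}\qquad\text{for all }t\in[0,T).
\end{equation}
The restriction $T\leq\theta$ can be replaced by $T<\infty$ in each of the following cases :
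\begin{itemize}
\item[$\alpha)$] $\Omega$ is strictly star-shaped and $F(0)\leq0$.
\item[$\beta)$] $\Omega=B_1$ and $m>M$. Then $C$ also depends on an upper bound for $F(0)$.
\end{itemize}
\end{thm}

\subsection{Functions close to a bubble}

\begin{Def}
Let $K>0$. A $K$-state of scale $r\in(0,1]$ is a pair $(\rho,c)$ on a domain $\cO=(\Omega-\xi)/r$ such that $\rho\geq0$, $\int\rho=m$, $c=0$ on $\partial\cO$, $c=G\rho$ if $\tau=0$, and
$$\|\rho\|_{C^{1/2}(\overline\cO)}+\|c\|_{C^2(\overline\cO)}+\|\nabla c\|_2\leq K .$$
For such a state we set
$$U=G\rho,\qquad H=\Gamma*\rho-U,\qquad\cB=\int_{\partial\cO}\Big(P(\rho)+\frac12|\nabla U|^2\Big),\qquad\zeta=\sqrt D+\cB .$$
A $K$-state is an $\eta$-bubble if $B_{1/\eta}\subset\cO$,
$$|\rho-Q|+|c-W|+|\nabla(c-W)|\leq\eta\quad\text{on }B_{1/\eta},$$
and
\begin{equation}\label{orth}
\int(\rho-Q)\,\psi_i=0\qquad\text{for }0\leq i\leq N .
\end{equation}
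\end{Def}

In statements about $K$-states, constants depend only on $\Omega,\tau,m,K$. They never depend on $\xi$ or $r$.

\begin{propo}\label{propo_static}
There exist $\eta_0,C>0$ such that every $\eta_0$-bubble with $D<\infty$ satisfies :
\begin{itemize}
\item[i)] $\displaystyle\int_{B_{10}\setminus B_{3/2}}\rho^q\leq C\zeta^2$.
\item[ii)] $\|\rho-Q\|_{L^2(B_2)}+\|\nabla(c-W)\|_{L^2(B_2)}\leq C\zeta$.
\item[iii)] $\displaystyle\Big|-\int j\cdot\nabla\psi+\int fZ-(N-2)\kappa\int_{B_2}(\rho-Q)\Big|\leq C\zeta^2$.
\end{itemize}
\end{propo}

\subsection{Motion of a bubble}

\begin{propo}\label{propo_motion}
There exist $\eta_1,k_0,C>0$ with the following property. Let $(\rho,c)$ be a solution on $[0,T)$, $J\subset(0,T)$ an open interval and $\eta\leq\eta_1$. Let $\xi,\lambda\in C^1(J)$ be such that, for each $t\in J$, the rescaling of $(\rho,c)(t)$ with center $\xi(t)$ and scale $\lambda(t)$ is an $\eta$-bubble. Let $\zeta(t)$ be the value of $\zeta$ for this state. Then
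$$|Y'+k\,\delta|\leq C\zeta^2\qquad\text{a.e. on }J,$$
where $\delta$ is a nondecreasing function, $k=(1+O(\eta))\,k_0$, and $Y=(1+O(\eta))\,\lambda^2$ is of class $C^1$.
\end{propo}

\section{Proofs}

\subsection{Preliminaries on solutions}

We use standard linear parabolic theory \cite{LSU,Lu}. Let $S(t)$ be the Dirichlet heat semigroup and $E$ the Neumann heat kernel. The spatial gradients of both kernels are bounded by $Ct^{-\frac{N+1}2}e^{-|x-y|^2/Ct}$. A solution satisfies
\begin{align}
c(t)&=S(t/\tau)c_0+\int_0^{t/\tau}S(s)\rho(t-\tau s)\,ds, \label{duh_c}\\
\rho(t,x)&=\int E(t,x,y)\rho_0(y)\,dy+\int_0^t\!\!\int\nabla_yE(t-s,x,y)\cdot(\rho^q\nabla c)(s,y)\,dy\,ds, \label{duh_rho}
\end{align}
where $t/\tau=\infty$ if $\tau=0$.

\begin{lem}\label{lem_local}
All initial data have a maximal solution. If $T_{max}<\infty$, then $\rho$ is unbounded. Every solution conserves mass and satisfies
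\begin{equation}\label{energy}
F(s)-F(t)=\int_s^tD\qquad\text{for }0\leq s\leq t .
\end{equation}
\end{lem}

\pf Replace $\rho^q$ by $\rho_+^q$. When $\rho$ stays in a bounded set of $C([0,T]\times\overline\Omega)$, $\nabla c$ is bounded by \eqref{duh_c}, and the last term of \eqref{duh_rho} is $O(\sqrt t)$ and uniformly H\"older continuous. Schauder's theorem gives a fixed point for small $T$. Testing with $\rho_-$ and with $1$ gives $\rho\geq0$ and the conservation of mass. If $\rho$ is bounded on $[0,T)$ with $T<\infty$, the same formulas show that $(\rho,c)(t)$ converges in $C\times C^1$ as $t\to T$, so the solution can be continued.

Testing \eqref{eq1} with $h(\rho+\epsilon)-h(\epsilon)$ and letting $\epsilon\to0$, we get by monotone and dominated convergence the time-integrated form of
$$\frac d{dt}\int\Phi(\rho)=-\int\rho^{-q}|\nabla\rho|^2+\int\nabla\rho\cdot\nabla c .$$
Moreover, $\frac d{dt}\int(\frac12|\nabla c|^2-\rho c)=\int j\cdot\nabla c-\tau\int c_t^2$. The sum gives \eqref{energy}. \fin

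\begin{lem}\label{lem_reg}
Let $A>0$ and $0<r\leq\ell_0$. Assume that a maximal solution satisfies $\rho\leq Ar^{-N}$ for $0\leq t\leq t_0$. Then, with constants depending only on $\Omega,\tau,m,A$ :
\begin{itemize}
\item[i)] $\|\nabla c\|_\infty\leq Cr^{1-N}$ and $\|\nabla c\|_2^2+\|c\|_\infty+|F|\leq Cr^{2-N}$ on $[0,t_0]$.
\item[ii)] The solution exists and satisfies $\rho\leq2Ar^{-N}$ on $[0,t_0+r^2/C]$.
\item[iii)] If $t_0\geq2r^2$, the rescalings of $(\rho,c)(t_0+r^2s)$, $-1\leq s\leq0$, with any center and with scale $r$, are $K$-states. Moreover, $\hat\rho$, $\hat c$ and $\nabla\hat c$ are uniformly H\"older continuous in $(s,y)$.
\end{itemize}
\end{lem}

\pf For $l>\frac N{N-1}$, we have
$$\|\nabla S(s)\rho\|_l\leq Cs^{-\frac12}\min\big(\|\rho\|_l,\ ms^{-\frac N2(1-\frac1l)}\big).$$
Splitting \eqref{duh_c} at $s=r^2$, we find
\begin{equation}\label{gradc}
\|\nabla c(t)\|_l\leq\|\nabla S(t/\tau)c_0\|_l+Cr^{1-N+\frac Nl}.
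\end{equation}
The cases $l=2$ and $l=\infty$ and the Gagliardo-Nirenberg inequality give i). As long as $\rho\leq2Ar^{-N}$, we have $|\rho^q\nabla c|\leq Cr^{-N-1}$, so \eqref{duh_rho} started at $t_0$ gives ii). For iii), note that the domains $\cO$ have uniformly smooth boundaries. The function $\hat\rho$ is a bounded solution of a heat equation with the bounded flux $\hat\rho^q\nabla\hat c$, so it satisfies uniform H\"older estimates of any order less than $1$. Local Schauder estimates then apply to $\hat c$. If $\tau=0$, the continuity of $\hat c$ and $\nabla\hat c$ in time follows from $\|Gg\|_\infty\leq C\|g\|_1^q\|g\|_\infty^{1-q}$ and interpolation. \fin

\subsection{Influence of the boundary}

\begin{lem}\label{lem_bord}
Every $K$-state of scale $r$ with $D<\infty$ satisfies :
\begin{itemize}
\item[i)] $\|\nabla(c-U)\|_{\frac{2N}{N-2}}^2+\int\rho^{-q}|\nabla\rho-\rho^q\nabla U|^2+\|\nabla P(\rho)-\rho\nabla U\|_{L^1(\cO)}^2\leq CD$.
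\item[ii)] $\cB\leq C(\sqrt D+r)$. If $\Omega$ is strictly star-shaped, then $\cB\leq C(\sqrt D+rF_+)$.
\item[iii)] There is a harmonic function $\Theta\geq|\nabla H|$ in $\cO$ with $\int\rho\,\Theta\leq C\cB$. In particular,
\begin{equation}\label{residu}
\int_\cO|\nabla P(\rho)-\rho\,\nabla\Gamma*\rho|+\int_{\partial\cO}P(\rho)\leq C\zeta .
\end{equation}
\end{itemize}
\end{lem}

\pf i) The elliptic estimate $\|\nabla(c-U)\|_{2N/(N-2)}\leq C\|f\|_2$ is invariant by dilation. By H\"older's inequality, $\int\rho^q|\nabla(c-U)|^2\leq Cm^q\|f\|_2^2$, which bounds the second term. For the third one, write $\nabla P(\rho)-\rho\nabla U=\rho^{1-q}(\nabla\rho-\rho^q\nabla U)$ and use the Cauchy-Schwarz inequality.

ii) We have $\nabla P(\rho)-\rho\nabla U=\dv\mathbb T$, where
$$\mathbb T=\Big(P(\rho)-\frac12|\nabla U|^2\Big)I+\nabla U\otimes\nabla U .$$
Hence, for any smooth field $X$, we have the Rellich-Pohozaev identity
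$$\int_{\partial\cO}\Big(P(\rho)+\frac12|\nabla U|^2\Big)X\cdot\nu=\int_\cO X\cdot\dv\mathbb T+\int_\cO\mathbb T:\nabla X .$$
Take $X(y)=X_0(\xi+ry)$, where $X_0\cdot\nu>0$ on $\partial\Omega$. Since $\|\mathbb T\|_1\leq C$ and $|\nabla X|\leq Cr$, the first bound follows. For $X_0=x-x_*$, the last integral equals $(N-2)\,r\,F(\rho,U)\leq(N-2)\,rF$.

iii) $H$ is the single layer potential with density $-\partial_\nu U=|\nabla U|$ on $\partial\cO$. By the $L^2$ boundedness of the gradient of single layer potentials \cite{FJR}, which is invariant by dilation,
$$\|\nabla H\|_{L^2(\partial\cO)}\leq C\|\nabla U\|_{L^2(\partial\cO)}.$$
Let $\Theta$ be harmonic with boundary values $|\nabla H|$. Since $|\nabla H|$ is subharmonic, $|\nabla H|\leq\Theta$. By Green's formula, $\int\rho\,\Theta=\int_{\partial\cO}|\nabla U||\nabla H|\leq C\cB$. \fin

\subsection{States with small dissipation}

\begin{lem}\label{lem_compact}
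Let $(\rho_n,c_n)$ be $K$-states with $r_n\to0$ and $D_n\to0$.
\begin{itemize}
\item[i)] If $y_n\in\overline\cO_n$ and $\liminf\rho_n(y_n)>0$, then $\operatorname{dist}(y_n,\partial\cO_n)\to\infty$. Along a subsequence, $(\rho_n,c_n)(y_n+\cdot)$ converges in $C_{loc}\times C^1_{loc}$ to $(Q_{z,l},\Gamma*Q_{z,l})$ for some $z$ and $l$.
\item[ii)] $\liminf F_n\geq0$.
\end{itemize}
\end{lem}

\pf i) We may assume $y_n=0$. Along a subsequence, $\cO_n$ tends to $\R^N$ or to a half-space, and $\rho_n$ tends to some $\rho\not\equiv0$, locally uniformly up to the boundary. Because the mass is bounded, $\Gamma*\rho_n\to\Gamma*\rho$ in $C^1_{loc}(\R^N)$. By Lemma \ref{lem_bord}, $\zeta_n\to0$, so \eqref{residu} gives $\nabla P(\rho)=\rho\nabla\Gamma*\rho$ in $\mathcal D'(\R^N)$. In particular $P(\rho)$ is Lipschitz. By Properties \ref{known} i), $\rho$ is radially nonincreasing about a point, so that $h(\rho)=(\Gamma*\rho-k)_+$ for a constant $k$. Then $\Gamma*\rho-k$ is a radial solution of the Lane-Emden equation, positive at its center. By ODE uniqueness, $\rho$ is a bubble.

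Suppose that the limit domain is a half-space. The functions $U_n$ are uniformly Lipschitz, so we may assume that $H_n$ converges to a harmonic function which equals $\Gamma*\rho$ on the boundary. By Lemma \ref{lem_bord} iii), its gradient vanishes where $\rho>0$, so it is constant. But $\Gamma*\rho$ is not constant on any hyperplane. So the limit domain is $\R^N$. Finally, any limit $c$ of $c_n$ belongs to $L^{2N/(N-2)}$ and solves $-\Delta c=\rho$, whence $c=\Gamma*\rho$.

ii) Starting from any subsequence, apply i) repeatedly. Each bubble has mass $M$, so after at most $m/M$ extractions, $\rho_n$ is the sum of finitely many bubbles, with fixed scales and diverging mutual distances, and of a remainder which tends to $0$ uniformly. The remainder is bounded in $L^1$, so it tends to $0$ in every $L^s$ with $s>1$. Since $\cF(Q_{z,l})=0$, we get $\cF(\rho_n)\to0$, and \eqref{Flow} concludes. \fin

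\subsection{Quantitative symmetry}

Cutting level sets into intervals and moving them toward a hyperplane is continuous Steiner symmetrization, as used in \cite{CHVY}. We need a version for approximate steady states.

\begin{lem}\label{lem_steiner}
Let $e$ be a unit vector and $0\leq\varphi\in C_c^1(\{x\cdot e>0\})$.
\begin{itemize}
\item[i)] Let $\cO$ be a smooth bounded domain, and let $0\leq g\in C(\overline\cO)\cap H^1(\cO)$ vanish near $0$. Set
$$\cR(g)=\int_\cO|\nabla P(g)-g\,\nabla(M\Gamma+\Gamma*g)|+\int_{\partial\cO}P(g).$$
Then $\int g\,\partial_e\varphi\geq-C_\varphi\cR(g)$. If $g=0$ in $B_8$, then
$$\sup_{B_3}|\nabla\Gamma*g|\leq C\,\cR(g).$$
The constants do not depend on $\cO$ or $g$.
\item[ii)] Let $0\leq g\in C(\overline B_1)\cap H^1(B_1)$ and $R=\int_{B_1}|\nabla P(g)-g\nabla Gg|$. Then $\int g\,\partial_e\varphi\geq-C_\varphi\sqrt R$.
\item[iii)] If a measure $\mu$ satisfies $\int\partial_e\varphi\,d\mu\geq0$ for all such $e$ and $\varphi$, then in $\R^N\setminus\{0\}$ it is a radially nonincreasing function.
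\end{itemize}
\end{lem}

\pf For $s>0$, the trace of $\{g>s\}$ on a line directed by $e$ is a countable union of intervals $I=(a_I,b_I)$, oriented by $e$. We write $\sum_I$ for the sum over these intervals, integrated over the lines and over $s$, so that $\int g\,\phi=\sum_I\int_I\phi$ for any function $\phi$. Let $z_I=e\cdot(a_I+b_I)/2$. Note that
\begin{equation}\label{test}
\int g\,\partial_e\varphi=\sum_I\big(\varphi(b_I)-\varphi(a_I)\big)\geq-C_\varphi\sum_{a_I\in\operatorname{supp}\varphi}\min(|I|,1).
\end{equation}

i) The functions $g_\epsilon=g\min(1,\operatorname{dist}(\cdot,\partial\cO)/\epsilon)$ satisfy $\limsup_{\epsilon\to0}\cR(g_\epsilon)\leq\cR(g)$. So we may assume that $g=0$ on $\partial\cO$. Let $\Xi=M\Gamma+\Gamma*g$. On almost every line $g$ is absolutely continuous, and $g(a_I)=g(b_I)$. Hence
\begin{equation}\label{st1}
\sum_I|\Xi(b_I)-\Xi(a_I)|\leq\sum_I\int_I|\partial_e(h(g)-\Xi)|\leq\cR(g).
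\end{equation}
For $I$ and $J$ on distinct lines, let $A_{IJ}=\int_I\int_J\partial_e\Gamma(x-y)$. This is antisymmetric and absolutely summable. It is the increment along $I$ of the potential of $J$. On the line of $I$, this potential is a decreasing function of $|x\cdot e-z_J|$. So $A_{IJ}$ has the sign of $z_J-z_I$. With $\varsigma_I=\operatorname{sign}z_I$, we deduce
$$\sum_I\varsigma_I\big(\Gamma*g(b_I)-\Gamma*g(a_I)\big)=\frac12\sum_{I,J}(\varsigma_I-\varsigma_J)A_{IJ}\leq0 .$$
Moreover, $\varsigma_I(\Gamma(b_I)-\Gamma(a_I))=-|\Gamma(b_I)-\Gamma(a_I)|$. Thus \eqref{st1} yields
\begin{equation}\label{st2}
M\sum_I|\Gamma(b_I)-\Gamma(a_I)|\leq\cR(g).
\end{equation}
If $a_I\in\operatorname{supp}\varphi$, then $\min(|I|,1)\leq C_\varphi|\Gamma(b_I)-\Gamma(a_I)|$. With \eqref{test}, this gives the first claim.

Assume now that $g=0$ in $B_8$, and let $|z|=4$, $z\perp e$. Then $|b_I-z|^2-|a_I-z|^2=|b_I|^2-|a_I|^2$, while $|a_I-z|$ and $|b_I-z|$ are comparable to $|a_I|$ and $|b_I|$. Therefore
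$$|\partial_e\Gamma*g(z)|\leq\sum_I|\Gamma(b_I-z)-\Gamma(a_I-z)|\leq C\sum_I|\Gamma(b_I)-\Gamma(a_I)|\leq C\cR(g).$$
Since $e$ is arbitrary, this bounds all tangential derivatives of $\Gamma*g$ on $\partial B_4$, hence its oscillation there. As $\Gamma*g$ is harmonic in $B_4$, the second claim follows.

ii) Let $g_+=\sum_{z_I>0}\mathbf 1_I$, $g_-=g-g_+$, $U=Gg$ and $U_\pm=Gg_\pm$. If $z_I>0$, then $a_I\notin\partial B_1$, so $g(a_I)\leq g(b_I)$. As in \eqref{st1}, we get $\int g_+\partial_eU\geq-R$.

For $z>0$, let $x^z$ be the reflection of $x$ in $\{x\cdot e=z\}$. If $x\cdot e>z$, then $g_-(x^z)\geq g_-(x)$. The maximum principle in the cap $B_1\cap\{x\cdot e>z\}$ gives $U_-(x^z)\geq U_-(x)$. Taking $z=z_I$ and $x=b_I$, we see that $\int g_+\partial_eU_-\leq0$. Hence, with $\omega=-\partial_\nu U_+$,
$$\frac12\int_{\partial B_1}\omega^2\,x\cdot e=-\int g_+\partial_eU_+\leq R .$$
In the same way, $g_+(x)\geq g_+(x^0)$ for $x\cdot e>0$, so that $\omega(x)\geq\omega(x^0)\geq0$ on the half-sphere $\Sigma=\partial B_1\cap\{x\cdot e>0\}$. It follows that $\int_\Sigma(\omega(x)-\omega(x^0))^2\,x\cdot e\leq2R$. By Green's formula,
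$$\sum_{z_I>0}|I|\,z_I=\int g_+\,x\cdot e=\int_\Sigma(\omega(x)-\omega(x^0))\,x\cdot e\leq C\sqrt R .$$
We conclude by \eqref{test}.

iii) Near any $x\neq0$, $\partial_e\mu$ is a nonpositive measure for $N$ independent directions, so $\mu\in BV_{loc}(\R^N\setminus\{0\})$. Using a countable dense set of directions, we see that the polar vector of $\nabla\mu$ is $-x/|x|$. \fin

\subsection{Proof of Proposition \ref{propo_static}}

The three estimates are obvious if $\zeta\geq1$, so we assume $\zeta\leq1$. We consider an $\eta$-bubble, and $o(1)$ denotes quantities which tend to $0$ with $\eta$, uniformly. On $B_{20}$, $\Gamma*\rho-W$ is $o(1)$ in $C^1$, because $\rho-Q$ is bounded in $L^1$ and is small on $B_{1/\eta}$. So is the harmonic function $H$, because $0\leq H\leq Cm\operatorname{dist}(\cdot,\partial\cO)^{2-N}$. Hence $\|U-W\|_{C^1(B_{20})}=o(1)$.

\step{First step} \emph{the density is nearly a function of the potential.} Set
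$$u=h(\rho),\qquad v=U-k,\qquad w=u-v,$$
where the constant $k$ is such that $w$ has mean zero on $B_{1/2}$. Then $k=\kappa+o(1)$ and $\|v-V\|_{C^1(B_{20})}=o(1)$. By Lemma \ref{lem_bord} i), $\int_{\{\rho>0\}}\rho^q|\nabla w|^2\leq C\zeta^2$. Since $\rho\geq1/C$ on $B_{1/2}$, Poincar\'e's inequality gives $\int_{B_{1/2}}w^2\leq C\zeta^2$. We claim that
\begin{equation}\label{hardy}
\int_{B_{10}}(u+v_+)^{p-1}w^2\leq C\zeta^2 .
\end{equation}
Let $\chi\geq0$ be a radial cut-off supported in $\{1/4\leq|y|\leq11\}$, equal to $1$ for $1/2\leq|y|\leq10$ and nonincreasing for $|y|\geq1/2$. The field $X=\chi\,y/|y|^N$ satisfies $\dv X\leq C\mathbf 1_{B_{1/2}}$ and $-X\cdot\nabla v\geq\chi/C$. Thus, for $0\leq\Psi\in W^{1,1}(B_{20})$,
\begin{equation}\label{ipp}
-\int X\cdot\nabla\Psi\leq C\int_{B_{1/2}}\Psi .
\end{equation}
We first take $\Psi=\rho w^2$, which is a $C^1$ function of $(\rho,v)$. Its gradient vanishes a.e. on $\{\rho=0\}$, and elsewhere
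$$\nabla\Psi=\rho^qw^2\,\nabla v+(\rho^qw^2+2\rho w)\nabla w .$$
So $\int\chi\rho^qw^2\leq C\zeta^2+C\int\chi\rho^q|w||\nabla w|$, and therefore $\int\chi\rho^qw^2\leq C\zeta^2$. Since $\rho^q=(u/p)^{p-1}$, this proves \eqref{hardy} on the set $\{v\leq2u\}$.

Next, let $\vartheta\geq0$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Take $\Psi=v^{p+2}\vartheta(u/v)$ where $v>0$, and $\Psi=0$ elsewhere. This is a Lipschitz function of $(\rho,v)$, it vanishes on $B_{1/2}$, and
$$\nabla\Psi=(p+2)v^{p+1}\vartheta\,\nabla v+v^{p+1}\vartheta'\,\big[\nabla w+(1-u/v)\nabla v\big].$$
Where $\vartheta'\neq0$, the quantities $u$, $v$, $|w|$ are comparable, so $v^{p+1}\leq C\rho^qw^2$. Then \eqref{ipp} gives
$$\int_{\{v>2u\}}\chi\,v^{p+1}\leq C\int\chi\rho^qw^2(1+|\nabla w|)\leq C\zeta^2 .$$
This completes the proof of \eqref{hardy}. Since $w\geq1/C$ on $B_{10}\setminus B_{3/2}$, we get assertion i). By the mean value theorem, we also get
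\begin{equation}\label{rho_v}
\|\rho-(v_+/p)^p\|_{L^2(B_{10})}\leq C\zeta .
\end{equation}

\step{Second step} \emph{the exterior field.} Let $0\leq\chi_o\leq1$ be smooth, equal to $0$ in $B_8$ and to $1$ outside $B_9$. We split
$$\rin=\rho\,\mathbf 1_{B_2},\qquad\rout=\chi_o\rho,\qquad\rmid=\rho-\rin-\rout,\qquad\varepsilon=\rin-Q .$$
By i), $\|\rmid\|_1+\|\rmid\|_2^2\leq C\zeta^2$. Since $W=M\Gamma$ outside $B_1$,
\begin{multline*}
\nabla P(\rout)-\rout\nabla(M\Gamma+\Gamma*\rout)=\chi_o^{2-q}\big(\nabla P(\rho)-\rho\nabla\Gamma*\rho\big)+P(\rho)\nabla\chi_o^{2-q}\\
+(\chi_o^{2-q}-\chi_o)\rho\nabla\Gamma*\rho+\rout\,\nabla\Gamma*\rmid+\rout\,\nabla\Gamma*\varepsilon .
\end{multline*}
In $L^1(\cO)$, the first term is $O(\zeta)$ by \eqref{residu}, and the next three are $O(\zeta^2)$ by i). The last one is at most $\|\varepsilon\|_1\sup_{B_2}(|\nabla\Gamma|*\rout)=o(1)\|\varepsilon\|_2$. Hence
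\begin{equation}\label{Rout}
\cR(\rout)\leq C\zeta+o(1)\|\varepsilon\|_2 .
\end{equation}
By Lemma \ref{lem_steiner} i), the same bound holds for $\sup_{B_3}|\nabla\Gamma*\rout|$. Harnack's inequality for $\Theta$ gives $\sup_{B_3}|\nabla H|\leq C\int\rho\,\Theta\leq C\zeta$. Finally, $\|\nabla\Gamma*\rmid\|_{L^2(B_2)}\leq C\zeta$. Altogether,
\begin{equation}\label{ext}
\|\nabla(U-\Gamma*\rin)\|_{L^2(B_2)}\leq C\zeta+o(1)\|\varepsilon\|_2 .
\end{equation}

\step{Third step} \emph{linearization.} In this step, norms are taken in $L^2(B_2)$. Let $\phi=v-V$, which is uniformly $o(1)$. The derivative of $s\mapsto(s_+/p)^p$ is continuous and equals $Q^q$ at $s=V$. So \eqref{rho_v} gives
\begin{equation}\label{eps_phi}
\|\varepsilon-Q^q\phi\|\leq C\zeta+o(1)\|\phi\| .
\end{equation}
Now $\phi-\Gamma*\varepsilon$ and $U-\Gamma*\rin$ differ by a constant. By \eqref{ext}, \eqref{eps_phi} and \eqref{orth},
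$$[\phi]:=\inf_{s\in\R}\|\phi-\Gamma*(Q^q\phi)-s\|+\sum_{i=0}^N\Big|\int Q^q\phi\,\psi_i\Big|\leq C\zeta+o(1)\|\phi\| .$$
We claim that $\|\phi\|\leq C[\phi]$ for all $\phi\in L^2(B_2)$. This is the known nondegeneracy of $V$ (see \cite{FW}), whose proof we recall. By compactness, it suffices to show that $[\phi]=0$ implies $\phi=0$. In that case $\phi=s+\Gamma*(Q^q\phi)$ extends to a solution of $\Delta\phi+Q^q\phi=0$ in $\R^N$, which we expand in spherical harmonics. By ODE uniqueness, the part of degree $0$ is a multiple of $y\cdot\nabla V+(N-2)V$, and the part of degree $1$ is a combination of the $\partial_iV$. Write a coefficient of degree $l\geq2$ as $V'(r)\,\omega(r)$. Then $\omega$ tends to $0$ at $0$ and at $\infty$, and
$$\omega''+\Big(\frac{N-1}r+\frac{2V''}{V'}\Big)\omega'=\frac{l(l+N-2)-(N-1)}{r^2}\,\omega .$$
The maximum principle gives $\omega=0$. So $Q^q\phi$ is a combination of $\dv(yQ)$ and of the $\partial_iQ$, and \eqref{ND} forces all the coefficients to vanish. This proves the claim.

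For small $\eta$, we conclude that $\|\phi\|+\|\varepsilon\|\leq C\zeta$. By \eqref{ext} and Lemma \ref{lem_bord} i), the function $c^{\rm ext}=c-\Gamma*\rin$ satisfies $\|\nabla c^{\rm ext}\|\leq C\zeta$. Assertion ii) follows.

At each point, either $V_+\leq2(u+v_+)$, or $0\leq V-u\leq V\leq2|\phi|$. Since $u-V=w+\phi$, \eqref{hardy} also gives
\begin{equation}\label{weighted}
\int_{B_2}(u+V_+)^{p-1}(u-V)^2\leq C\zeta^2 .
\end{equation}

\step{Last step} \emph{a local virial identity.} Since $\cF(Q)=0$ and $W=V+\kappa$,
$$\cF(\rin)=-\kappa\int\varepsilon+\int_{B_2}\big[\Phi(\rho)-\Phi(Q)-V\varepsilon\big]-\frac12\int\varepsilon\,\Gamma*\varepsilon .$$
By convexity, the bracket lies between $0$ and $(u-V)\varepsilon\leq C(u+V_+)^{p-1}(u-V)^2$. Hence, by \eqref{weighted},
\begin{equation}\label{Fin}
\cF(\rin)=-\kappa\int\varepsilon+O(\zeta^2).
\end{equation}
Let $\chi_1\in C_c^\infty(B_3)$ be equal to $1$ on $B_2$. We have $p\,|\rho^{1-q}-Q^{1-q}|=|u-V_+|\leq|u-V|$. So \eqref{weighted} and i) give $\int\rho^q(\chi_1\rho^{1-q}-Q^{1-q})^2\leq C\zeta^2$. Using the Cauchy-Schwarz inequality, then $\rho^{1-q}j=\nabla P(\rho)-\rho\nabla c$ and i) again, we obtain
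\begin{align*}
-\int j\cdot\nabla\psi=\int Q^{1-q}\,y\cdot j&=\int\chi_1\,y\cdot(\nabla P(\rho)-\rho\nabla c)+O(\zeta^2)\\
&=-N\int P(\rin)-\int\rin\,y\cdot\nabla c+O(\zeta^2)\\
&=-(N-2)\,\cF(\rin)-\int\rin\,y\cdot\nabla c^{\rm ext}+O(\zeta^2).
\end{align*}
In the last line we used $NP=(N-2)\Phi$ and the homogeneity of $\Gamma$. Replacing $\rin$ by $Q$ in the last integral costs $O(\zeta^2)$. Since $\Delta c^{\rm ext}=f$ in $B_2$,
$$-\int Q\,y\cdot\nabla c^{\rm ext}=-\int c^{\rm ext}\Delta Z=-\int fZ .$$
With \eqref{Fin}, this proves iii). \fin

\subsection{Proof of Proposition \ref{propo_motion}}

Hats refer to the rescaling with center $\xi(t)$ and scale $\lambda(t)$. Time is not rescaled.

\step{First step} \emph{the parameters.} By \eqref{orth}, $\int\rho(t,x)\,\psi_i(\frac{x-\xi}\lambda)\,dx$ is constant. Differentiating, we find
$$-\int\hat j\cdot\nabla\psi_i=\lambda\xi'\cdot\int\hat\rho\,\nabla\psi_i+\lambda\lambda'\int\hat\rho\,y\cdot\nabla\psi_i .$$
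By \eqref{ND}, this linear system in $(\lambda\xi',\lambda\lambda')$ is uniformly invertible for small $\eta$. Its left-hand side is $O(\zeta)$. It is also bounded, being equal to $\int(\hat\rho\,\Delta\psi_i+\hat\rho^q\nabla\hat c\cdot\nabla\psi_i)$. Thus
\begin{equation}\label{speed}
|\lambda\xi'|+|\lambda\lambda'|\leq C\min(\zeta,1).
\end{equation}
By Proposition \ref{propo_static} ii), the equation for $i=0$ then reads
\begin{equation}\label{mod1}
-\int\hat j\cdot\nabla\psi=-\alpha_0\lambda\lambda'+O(\zeta^2).
\end{equation}
Let $b=\tau\int(\hat c-W)Z$, which is $O(\eta)$. We have
$$\tau\lambda^2\partial_t\hat c=\hat f+\tau\lambda\xi'\cdot\nabla\hat c+\tau\lambda\lambda'\big(y\cdot\nabla\hat c+(N-2)\hat c\big).$$
Multiply by $Z$ and integrate. By \eqref{speed} and Proposition \ref{propo_static} ii), replacing $\nabla\hat c$ by $\nabla W$ costs $O(\zeta^2)$. Since $\int Z\nabla W=0$,
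\begin{equation}\label{mod2}
\int\hat fZ=\lambda^2b'-(N-2)\lambda\lambda'b-\tau\|Z\|_2^2\,\lambda\lambda'+O(\zeta^2).
\end{equation}
Set $\alpha=\alpha_0+\tau\|Z\|_2^2$ and define $Y$ by
$$Y^{1-\frac N2}=\lambda^{2-N}\Big(1+\frac{N-2}\alpha\,b\Big).$$
The main terms of \eqref{mod1} and \eqref{mod2} add up to $\frac\alpha{N-2}\lambda^N(Y^{1-N/2})'=-\frac\alpha2(\lambda^2/Y)^{N/2}\,Y'$. So Proposition \ref{propo_static} iii) gives
\begin{equation}\label{law}
Y'=-k\int_{B_2}(\hat\rho-Q)+O(\zeta^2),\qquad k=k_0\Big(\frac Y{\lambda^2}\Big)^{\frac N2},\qquad k_0=\frac{2(N-2)\kappa}\alpha .
\end{equation}

\step{Second step} \emph{the trapped mass.} We set
$$\hat\beta(y)=(1+Q(0))\,(4-|y|^2)_+^4,\qquad\delta(t)=\int\min(\hat\rho,\hat\beta)\,dy-M .$$
Since $\hat\beta>\hat\rho$ on $B_{3/2}$, Proposition \ref{propo_static} i) shows that $\delta=\int_{B_2}(\hat\rho-Q)+O(\zeta^2)$. In view of \eqref{law}, it only remains to prove that $\delta$ is nondecreasing. Let $\beta(t,x)=\lambda^{-N}\hat\beta(\frac{x-\xi}\lambda)$, so that $\delta=m-M-\int(\rho-\beta)_+$.

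We use an inequality of Kato type. Let $\beta_\epsilon=\beta+\epsilon$ and $z=\rho-\beta_\epsilon$. Let $\vartheta_n(z)=\min(nz_+,1)$, and let $\Sigma_n$ be its primitive vanishing at $0$. Then
\begin{align*}
\frac d{dt}\int\Sigma_n(z)=&-\int\big[\nabla z-(\rho^q-\beta_\epsilon^q)\nabla c\big]\cdot\nabla\vartheta_n(z)+\epsilon^q\int_{\partial\Omega}\vartheta_n(z)\,\partial_\nu c\\
&+\int\vartheta_n(z)\big[\Delta\beta-\dv(\beta_\epsilon^q\nabla c)-\beta_t\big].
\end{align*}
As $s\mapsto s^q$ is Lipschitz on $[\epsilon,\infty)$, the first term is at most
$$\frac n4\int_{\{0<z<1/n\}}(\rho^q-\beta_\epsilon^q)^2|\nabla c|^2\leq\frac{C_\epsilon}n .$$
We integrate in time, let $n\to\infty$, and then let $\epsilon\to0$. Since $\beta_\epsilon^q\to\beta^q$ in $W^{1,1}(\Omega)$, we get in the sense of distributions
\begin{equation}\label{kato}
\frac d{dt}\int(\rho-\beta)_+\leq\int_{\{\rho>\beta>0\}}\big[\Delta\beta-\nabla\beta^q\cdot\nabla c-\beta^q\Delta c-\beta_t\big].
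\end{equation}
On the set of integration, $|y|>3/2$ and $\hat\beta<\hat\rho\leq\eta$. So $d=2-|y|$ satisfies $0<d\leq C\eta^{1/4}$, and the radial derivative of $\hat c$ is at most $-1/C$ there. By \eqref{speed}, the bracket in \eqref{kato} is at most
$$\lambda^{-N-2}\big[Cd^2-C^{-1}d^{4q-1}+Cd^{4q}+Cd^3\big].$$
Since $N\geq3$, we have $4q-1<2$, and this is negative for small $\eta$. Hence $\delta$ is nondecreasing. \fin

\subsection{Bubbles in a ball}

The next lemma is only needed for case $\beta)$ of Theorem \ref{thm_apriori}, and thus for Theorem \ref{thm_mass} iv).

\begin{lem}\label{lem_ball}
Let $\Omega=B_1$, $m>M$ and $L>0$. There exist $\eta_2,C>0$, depending also on $L$, such that every $\eta_2$-bubble of scale $r$ with $F\leq Lr^{N-2}$ satisfies $\cB\leq C\sqrt D$.
\end{lem}

\pf By Lemma \ref{lem_bord} ii), $\cB\leq C(\sqrt D+r^{N-1})$. So it suffices to exclude a sequence of $\eta_n$-bubbles with $\eta_n\to0$ and $\sqrt{D_n}=o(r_n^{N-1})$. For such a sequence, $r_n\to0$ and $\zeta_n\leq Cr_n^{N-1}$. We extract subsequences freely.

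\step{First step} \emph{a nonzero limit of the outer part.} Let $\tilde\rho_n$ and $\tilde\rho_n^{\rm out}$ be the functions $\rho_n$ and $\rho_n^{\rm out}$ scaled back to $\Omega$. By Lemma \ref{lem_bord} i),
$$\int_\Omega|\nabla P(\tilde\rho_n)-\tilde\rho_n\nabla G\tilde\rho_n|\leq Cr_n^{1-N}\sqrt{D_n}\to0 .$$
By Lemma \ref{lem_steiner} ii) and iii), $\tilde\rho_n$ tends to a measure $\mu$ of mass $m$, which is a radially nonincreasing function away from $0$. It has an atom at $\lim\xi_n$. Hence $\xi_n\to0$ and $\tilde\rho_n^{\rm out}\rightharpoonup\mu-M\delta_0\neq0$.

Let $\epsilon_0>0$ be a small constant, fixed below. Let $s_n$ be the largest $s\leq1/4$ such that $\int_{B(\xi_n,s)}\tilde\rho_n^{\rm out}\leq\epsilon_0$. The rescalings $g_n$ of $\tilde\rho_n^{\rm out}$ with center $\xi_n$ and scale $s_n$ converge vaguely to a measure $\mu'$. We claim that $\mu'$ is nonzero and radially nonincreasing away from $0$. If $\lim s_n>0$, then $\mu'$ is a dilate of $\mu-M\delta_0$. If $s_n\to0$, then $\mu'(\overline B_1)\geq\epsilon_0$. Moreover, \eqref{Rout} and Proposition \ref{propo_static} ii) give
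$$\cR(g_n)\leq C(s_n/r_n)^{N-1}\zeta_n\leq Cs_n^{N-1}\to0,$$
and Lemma \ref{lem_steiner} i) and iii) apply.

\step{Second step} \emph{the bubble empties its neighbourhood.} We work at the scale $s_n$ and drop the index. Thus $g=g_n$, and $\rho,\rin,\rmid,U,H$ are taken at this scale, at which the domain contains $B_2$. By Lemma \ref{lem_bord} i), Proposition \ref{propo_static} i) and $|\nabla\chi_o|^2\leq C\chi_o$,
\begin{equation}\label{ball1}
\int g^{-q}|\nabla g-g^q\nabla U|^2+\int g\,(\rho-g)+\int(\rmid)^2\leq C(s_n/r_n)^N\zeta_n^2\leq C .
\end{equation}
Let $\chi\in C_c^\infty(B_1)$, with $0\leq\chi\leq1$ and $\chi=1$ on $B_{3/4}$. Set
$$I_1=\int\chi^{2N}\big(g^{-q}|\nabla g|^2+g^q|\nabla U|^2\big),\qquad I_2=\int\chi^{2N}g^2 .$$
By Young's inequality, $\int\chi^{2N-2}g^{2-q}\leq C+I_2$. Insert the weight $\chi^{2N}$ in the first term of \eqref{ball1} and expand the square. The cross term involves
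$$\int\chi^{2N}\nabla g\cdot\nabla U=\int\chi^{2N}g\rho-\int g\,\nabla\chi^{2N}\cdot\nabla U\leq C+CI_2+\frac14I_1 ,$$
so $I_1\leq C+CI_2$. The inequalities of H\"older and Sobolev give
$$I_2\leq\epsilon_0^q\,\|\chi^Ng^{1-q/2}\|_{\frac{2N}{N-2}}^2\leq C\epsilon_0^q\,(1+I_1+I_2).$$
For small $\epsilon_0$, we conclude that $I_1+I_2\leq C$.

In particular $\rho-\rin$ is bounded in $L^2(B_{3/4})$, so $\nabla(U-\Gamma*\rin)$ is bounded in $L^{2N/(N-2)}(B_{1/2})$. By H\"older's inequality and the bound on $I_1$, $\int_{B_{1/2}}g^q|\nabla\Gamma*\rin|^2\leq C$. On the support of $g$ we have $|\nabla\Gamma*\rin|\geq|y|^{1-N}/C$. Therefore
$$\int_{B_{1/2}}\frac g{|y|^N}\leq\Big(\int_{B_{1/2}}g^q|y|^{2-2N}\Big)^{\frac1{2-q}}\Big(\int_{B_{1/2}}g^2\Big)^{\frac{1-q}{2-q}}\leq C .$$
So $\int_{B_{1/2}}|y|^{-N}d\mu'<\infty$. Since $\mu'$ is radially nonincreasing away from $0$, this forces $\mu'=0$, a contradiction. \fin

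\subsection{Proof of Theorem \ref{thm_apriori}}

Let $K$ be given by Lemma \ref{lem_reg} with $A=3^NQ(0)$. We fix a small $\eta\leq\eta_1$, with also $\eta\leq\eta_2$ in case $\beta)$. By \eqref{ND} and the inverse function theorem, we may assume that $Q$ is the only bubble which satisfies \eqref{orth} and is within $\eta$ of $Q$ on $B_2$. The number $\theta$ is chosen in the last step, in terms of $\Omega,\tau,m$ only.

If the theorem is false, there is a sequence of solutions which violate \eqref{apriori} with $C=n$. Decreasing $T$ slightly, we may assume that each of them exists beyond $T$. We drop the index $n$, and $o(1)$ now refers to $n\to\infty$. Let $a$ be the largest number such that
\begin{equation}\label{gauge}
\|\rho(t)\|_\infty\leq Q(0)\,\sigma(t)^{-N}\ \text{ on }[0,T),\qquad\text{where }\sigma(t)=\sqrt{a(T-t)} .
\end{equation}
Equality holds at some time $t_*<T$. By assumption $a(1+T/\ell_0^2)\to0$, that is,
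$$a=o(1),\qquad\sigma(0)=o(\ell_0).$$

\step{First step} \emph{uniformly in $t\in[0,T)$,}
\begin{equation}\label{small}
\int_0^tD=o(1)\,\sigma(t)^{2-N}.
\end{equation}
Let $r=\sigma(t)$, $t'=t+\frac{T-t}4$ and $t''=t+\frac{T-t}2$. By \eqref{gauge}, \eqref{energy} and Lemma \ref{lem_reg} i), $\int_0^{t''}D\leq Cr^{2-N}$. The interval $[t',t'']$ has length $r^2/4a$, so it contains a time $s$ with $r^ND(s)\leq Ca$. Moreover $s\geq2r^2$. Lemma \ref{lem_compact} ii) gives $F(t)\geq F(s)\geq-o(1)\,r^{2-N}$. As $F(0)\leq C\ell_0^{2-N}=o(1)\,r^{2-N}$, \eqref{small} follows.

\step{Second step} \emph{concentration at the scale $\sigma$ occurs only in bubbles.} Consider a sequence of points $(t,x)$ such that $\sigma(t)^N\rho(t,x)$ stays away from $0$. By Lemma \ref{lem_reg} ii), $\rho\leq2\ell_0^{-N}$ up to the time $\ell_0^2/C$. Hence
\begin{equation}\label{late}
t\geq\ell_0^2/C,\qquad\text{and so}\qquad t/\sigma(t)^2\to\infty .
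\end{equation}
By \eqref{small}, there are times $s\leq t$ with $t-s=o(\sigma(t)^2)$ and $\sigma(t)^ND(s)\to0$. Apply Lemma \ref{lem_compact} i) at these times, and use the continuity in time given by Lemma \ref{lem_reg} iii). Along a subsequence, the rescalings of $(\rho,c)(t)$ with center $x$ and scale $\sigma(t)$ converge to some $(Q_{z,l},\Gamma*Q_{z,l})$, on domains which exhaust $\R^N$. By \eqref{gauge}, $l\geq1$.

\step{Third step} \emph{following one bubble.} We call a triple $(t,\xi,\lambda)$ good if $\lambda\leq3\sigma(t)$ and if the rescaling of $(\rho,c)(t)$ with center $\xi$ and scale $\lambda$ is an $\eta$-bubble. For a good triple, $\rho(t,\xi)\geq(Q(0)-\eta)\lambda^{-N}$. So $\lambda\geq\sigma(t)/2$, and the second step applies to any sequence of good triples. At the scale $\lambda$, the limit is a bubble which satisfies \eqref{orth} and is within $\eta$ of $Q$ on $B_2$. It is therefore $Q$. This shows that, uniformly,
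\begin{equation}\label{improve}
\text{good triples give $o(1)$-bubbles.}
\end{equation}

Now apply the second step at a maximum point of $\rho(t_*)$. The limit attains its maximum $Q(0)$ at the origin, so it is $Q$. By \eqref{ND} and the inverse function theorem, a small change of center and scale produces a good triple $(t_*,\xi_*,\lambda_*)$ with $\lambda_*=(1+o(1))\sigma(t_*)$.

The functions $(t,\xi,\lambda)\mapsto\int\rho(t,x)\psi_i(\frac{x-\xi}\lambda)\,dx$ are $C^1$, by the weak form of \eqref{eq1}. By the implicit function theorem and \eqref{improve}, a locally unique $C^1$ curve of good triples passes through any good triple with $\lambda<3\sigma$. Let $J=(t_-,t_+)$ be the maximal open interval on which the curve through $(t_*,\xi_*,\lambda_*)$ is good and satisfies $\lambda<3\sigma$. By \eqref{late}, $t_->0$. By \eqref{speed}, the curve has a limit at $t_-$, and this limit is good. The same holds at $t_+$ if $t_+<T$. By maximality,
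\begin{equation}\label{exit}
\lambda(t_-)=3\sigma(t_-),\qquad\text{and}\qquad\lambda(t_+)=3\sigma(t_+)\ \text{ if }t_+<T .
\end{equation}

\step{Last step} \emph{concavity.} By \eqref{improve}, Proposition \ref{propo_motion} applies on $J$, with $Y=(1+o(1))\lambda^2$ and $k=(1+o(1))k_0$. By Lemma \ref{lem_bord} ii),
\begin{equation}\label{zeta}
\zeta^2\leq C\sigma^ND+C\sigma^2 .
\end{equation}
Cut $[s,T)$ at the times when $\sigma=2^{-i}\sigma(s)$. By \eqref{small},
$$\int_s^T\sigma^ND\leq o(1)\sum_{i\geq0}4^{-i}\sigma(s)^2=o(1)\,\sigma(s)^2 .$$
Also $\int_s^T\sigma^2\leq\theta\,\sigma(s)^2$. So we can fix $\theta$ such that, for large $n$,
\begin{equation}\label{ode}
\Big|Y(t)-Y(s)+\int_s^tk\,\delta\Big|\leq\frac{\sigma(s)^2}{10}\qquad\text{for all }s<t\text{ in }J .
\end{equation}
In cases $\alpha)$ and $\beta)$, Lemma \ref{lem_bord} ii) and Lemma \ref{lem_ball} respectively remove the term $C\sigma^2$ from \eqref{zeta}. Then \eqref{ode} holds with no restriction on $T$.

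We claim that $k_0\,\delta(t_*)\leq3a$. We may assume $\delta(t_*)>0$, so that $\delta>0$ after $t_*$. Let $t_1=(t_*+T)/2$. On $J\cap[t_*,t_1]$, \eqref{ode} gives $Y\leq\frac65\sigma(t_*)^2\leq\frac{12}5\sigma^2$. By \eqref{exit}, it follows that $t_1\in J$. Since $t_1-t_*=\sigma(t_*)^2/2a$,
$$0\leq Y(t_1)\leq\frac65\,\sigma(t_*)^2-(1-o(1))\,k_0\,\delta(t_*)\,\frac{\sigma(t_*)^2}{2a},$$
which proves the claim.

Since $\delta$ is nondecreasing, we get $k\delta\leq4a$ on $(t_-,t_*]$. For $s$ in this interval, \eqref{ode} gives
$$Y(s)\leq Y(t_*)+4a(t_*-s)+\frac{\sigma(s)^2}{10}\leq5\,\sigma(s)^2 .$$
Letting $s\to t_-$ contradicts \eqref{exit}. \fin

\subsection{Proof of Theorem \ref{thm_rate}}

Here constants may depend on the solution. Theorem \ref{thm_apriori}, applied from an initial time larger than $T-\theta$, gives
\begin{equation}\label{typeI}
\|\rho(t)\|_\infty\leq C(T-t)^{-N/2}\qquad\text{on }[0,T).
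\end{equation}
By \eqref{Flow}, it follows that $-F(t)\leq C(T-t)^{1-N/2}$.

\step{First step} \emph{blow-up limits.} Let $t_n\to T$ and $x_n\in\overline\Omega$. Rescale the solution around $(t_n,x_n)$ with scale $\sqrt{T-t_n}$. By Lemma \ref{lem_reg}, a subsequence converges locally uniformly to a weak solution $(\rho_\infty,c_\infty)$ for $s\leq0$, in $\R^N$ or in a half-space. It has mass at most $m$, and
\begin{equation}\label{ancient}
\|\rho_\infty(s)\|_\infty\leq C(1-s)^{-\frac N2},\qquad\|\nabla c_\infty(s)\|_2^2+\|c_\infty(s)\|_\infty\leq C(1-s)^{1-\frac N2}.
\end{equation}
If $j_\infty=0$, then $\rho_\infty$ does not depend on $s$, so $\rho_\infty=0$ by \eqref{ancient}.

The same conclusion holds if $\int\rho_\infty(s)\leq M$ for all $s$. Indeed, the rescaled total dissipation is bounded, so $j_\infty$ and $f_\infty$ are square integrable in space-time. Hence so is $\nabla\rho_\infty$ on bounded time intervals. The proof of \eqref{energy} thus applies to the limit. Its energy is nonnegative by Properties \ref{known} ii), and tends to $0$ as $s\to-\infty$ by \eqref{ancient}. So $j_\infty=0$.

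\step{Second step} \emph{lower bounds.} By Lemma \ref{lem_reg} ii), for $t$ close to $T$ there is $(t',x')$ with $t'\leq t$ and $\rho(t',x')\geq(T-t)^{-N/2}/C$. By \eqref{typeI}, $T-t'\leq C(T-t)$. So blow-up limits around such points $(t',x')$ are nonzero. If $(T-t)^{N/2-1}(F(0)-F(t))$ tended to $0$ along a sequence $t\to T$, the corresponding limit would have $j_\infty=0$, which is impossible. This proves the lower bound on $-F$, and \eqref{Flow} then gives the lower bound on $\|\rho(t)\|_\infty$. Whence i).

\step{Third step} \emph{Dirac masses.} By \eqref{gradc} with $l=p$,
\begin{equation}\label{flux}
\|\rho^q\nabla c\|_1\leq m^q\|\nabla c\|_p\leq C(T-t)^{-1/2}.
\end{equation}
So $\frac d{dt}\int\rho\varphi$ is integrable on $(0,T)$ for all $\varphi\in C^2(\overline\Omega)$ with $\partial_\nu\varphi=0$. By density, $\rho(t)$ has a weak limit $\mu$ as $t\to T$. Let $\cS'=\{x:\mu(\{x\})>M\}$. If $x_n\to x_0$, the blow-up limits have mass at most $\mu(\{x_0\})$ at every time. By the first step,
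\begin{equation}\label{vanish}
(T-t)^{N/2}\rho(t,x)\to0\quad\text{as }(t,x)\to(T,x_0),\qquad\text{for every }x_0\notin\cS' .
\end{equation}
By i), $\cS'$ is nonempty. It has fewer than $m/M$ elements, and $\cS'\subset\cS$. To prove ii) and iii), it remains to show that $x_0\notin\cS'$ is not a blow-up point.

\step{Last step} \emph{local boundedness.} We follow the idea of \cite{GK2}. Let $y_r(t)$ be the supremum of $\rho$ on $[0,t]\times(\Omega\cap B(x_0,r))$. Let $r<r'\leq1$ and $d=r'-r$. Split $\rho$ in \eqref{duh_c} into its parts inside and outside $B(x_0,r')$. In $B(x_0,r+d/2)$, we get $|\nabla c|\leq Cy_{r'}^{1-1/N}+Cd^{1-N}$, hence $\rho^q|\nabla c|\leq Cy_{r'}^{1+1/N}+Cd^{-N-1}$. Using \eqref{flux} outside this ball, we deduce from \eqref{duh_rho} that
\begin{equation}\label{loc}
y_r(t)\leq Cd^{-N-1}+C\int_0^t(t-s)^{-\frac12}\,y_{r'}(s)^{1+\frac1N}\,ds .
\end{equation}
Let $\epsilon>0$. By \eqref{vanish}, there is $R\leq1$ such that $y_R(s)^{1/N}\leq\epsilon(T-s)^{-1/2}$ for $s$ close to $T$. Fix $T'<T$ and set $z(r)=\sup_{t\leq T'}(T-t)^{1/4}y_r(t)$. Since $\int_0^t(t-s)^{-1/2}(T-s)^{-3/4}ds\leq C(T-t)^{-1/4}$, \eqref{loc} gives
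$$z(r)\leq C_\epsilon(r'-r)^{-N-1}+C\epsilon\,z(r')\qquad\text{for }r<r'\leq R .$$
Choose $\epsilon$ with $C\epsilon\leq2^{-N-2}$ and iterate along $r_i=(1-2^{-i})R$. This bounds $z(R/2)$ independently of $T'$. Hence $y_{R/2}(s)^{1+1/N}\leq C(T-s)^{-1/3}$, and \eqref{loc} shows that $y_{R/4}$ is bounded. \fin

\subsection{Proof of Theorem \ref{thm_mass}}

i) If $m\leq M$, then $F\geq0$ by \eqref{Flow} and Properties \ref{known} ii). So $T_{max}=\infty$ by Theorem \ref{thm_rate} i). If $m<M$, the same inequalities bound $\int\Phi(\rho)$. Suppose that $\rho$ is unbounded. For small $r$, consider the first time when $\|\rho\|_\infty=r^{-N}$. At this time, the H\"older estimate of Lemma \ref{lem_reg} iii) gives $\int\Phi(\rho)\geq r^{2-N}/C$. Letting $r\to0$ yields a contradiction.

ii) If the implication fails, there are solutions with $n\ell_0^2\leq\theta$, $F(0)<-\gamma\ell_0^{2-N}$ and $T_{max}>T:=n\ell_0^2$, where $n\to\infty$. By Theorem \ref{thm_apriori}, $\rho\leq C\ell_0^{-N}$ on $[0,T/2]$. By \eqref{energy} and Lemma \ref{lem_reg} i), there is $s\in[T/4,T/2]$ with $\ell_0^ND(s)\leq C/n$. Lemma \ref{lem_compact} ii) gives $\liminf\ell_0^{N-2}F(s)\geq0$. This contradicts $F(s)\leq F(0)$.

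The conditions are open in $C(\overline\Omega)\times C^1(\overline\Omega)$. To fulfil them, fix $x_0\in\Omega$ and take $\rho_0=\frac mMQ_{x_0,r}$ and $c_0=G\rho_0$. As $r\to0$, $\ell_0$ is comparable to $r$, and
$$r^{N-2}F(0)\longrightarrow\cF\Big(\frac mMQ\Big)=\Big[\Big(\frac mM\Big)^{2-q}-\Big(\frac mM\Big)^2\Big]\int\Phi(Q)<0 .$$

iii) Suppose that the solution is global. Letting $T\to\infty$ in case $\alpha)$ of Theorem \ref{thm_apriori}, we get $\rho\leq C\ell_0^{-N}$ for all times. So $F$ is bounded and $D(t_n)\to0$ for some $t_n\to\infty$. Lemma \ref{lem_bord} ii), at the fixed scale $\ell_0$, gives $\int_{\partial\Omega}|\nabla G\rho(t_n)|^2\to0$. But $\int_{\partial\Omega}|\nabla G\rho(t_n)|=m$, a contradiction.

iv) By scaling, we may assume $\Omega=B_1$. In view of i), we only have to exclude a global solution with $m>M$. By case $\beta)$ of Theorem \ref{thm_apriori}, such a solution is bounded. So there are $t_n\to\infty$ such that $D(t_n)\to0$ and $\rho(t_n)$ converges uniformly to some $\rho_\infty$ of mass $m$. By Lemma \ref{lem_bord} i) and Lemma \ref{lem_steiner} ii) and iii), $\rho_\infty$ is radially nonincreasing and $\nabla P(\rho_\infty)=\rho_\infty\nabla G\rho_\infty$. Hence $h(\rho_\infty)=(G\rho_\infty-k)_+$ for a constant $k$. By ODE uniqueness, $\rho_\infty$ is the restriction of a bubble to $B_1$. So $m\leq M$, a contradiction. \fin

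\end{document}
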